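\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
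\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cleq}{\preccurlyeq}
\newcommand{\cgeq}{\succcurlyeq}
\newcommand{\tp}{\intercal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Uniqueness of the Parisi measure for vector spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The limit free energy of a convex mean-field vector spin glass is the infimum of the Parisi functional over increasing matrix-valued paths. We prove that the minimizer is unique if the covariance function $\xi$ is strictly convex. If $\xi$ is only convex, then the image of the minimizer under $\nabla\xi$ is unique, which is best possible. The single-spin measure is arbitrary with compact support, and no genericity, symmetry or perturbation is needed. We also treat the formula with constrained self-overlap and give a stability estimate. In place of convexity of the functional, the proof uses a Perron--Frobenius argument for a regularized critical point equation.
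\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Spins take values in $\R^D$ and are weighted by a nonzero finite measure $P_1$ supported in the closed unit ball. We denote by $\S^D$, $\S^D_+$ and $\S^D_{++}$ the symmetric, positive semi-definite and positive definite $D\times D$ matrices. The notation $a\cleq b$ means $b-a\in\S^D_+$, and $a\cdot b$ and $|a|$ are the entry-wise inner product and its norm.

Let $(H_N(\sigma))_{\sigma\in\R^{D\times N}}$ be a centered Gaussian field with covariance $N\xi(\sigma\sigma'^\tp/N)$. The free energy with self-overlap correction is
\[
F_N=\frac1N\E\log\int\exp\Big(H_N(\sigma)-\frac N2\xi\Big(\frac{\sigma\sigma^\tp}{N}\Big)\Big)\,\d P_1^{\otimes N}(\sigma).
\]
All that we require of $\xi:\R^{D\times D}\to\R$ is the following:
\begin{enumerate}[label=(H\arabic*)]
\item $\xi(a)=\xi(a^\tp)$, and $\xi$ has a locally Lipschitz gradient;
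\item\label{H2} $\nabla\xi(a)\cgeq\nabla\xi(b)\cgeq0$ whenever $a\cgeq b\cgeq0$;
\item\label{H3} $\xi$ is convex on $\S^D_+$.
\end{enumerate}
The first two conditions follow from the standing assumptions of \cite{chen}. The third is the condition under which the Parisi formula is known.

Let $\Pi$ be the set of left-continuous paths $[0,1]\to\S^D_+$ that are increasing (in the weak sense) for $\cleq$. Two paths are identified if they agree on $(0,1]$. Let $\mathfrak R$ be the Ruelle probability cascade with uniformly distributed overlap. For $r\in\Pi$, let $\mathsf g^r$ be the centered $\R^D$-valued Gaussian process on $\supp\mathfrak R$ with $\E\,\mathsf g^r(\mathbf h)\mathsf g^r(\mathbf h')^\tp=r(\mathbf h\cdot\mathbf h')$; see \cite[Section~4]{CM}. Put
\begin{equation}\label{e.psi}
\psi(r)=-2\,\E\log\iint\exp\Big(\mathsf g^r(\mathbf h)\cdot\sigma-\frac12r(1)\cdot\sigma\sigma^\tp\Big)\,\d P_1(\sigma)\,\d\mathfrak R(\mathbf h).
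\end{equation}
With $\theta(a)=a\cdot\nabla\xi(a)-\xi(a)$, the \emph{Parisi functional} with enrichment $q\in\Pi$ is
\[
\sP_q(\pi)=-\frac12\psi(q+\nabla\xi\circ\pi)+\frac12\int_0^1\theta(\pi(s))\,\d s,\qquad\pi\in\Pi.
\]
The Parisi formula reads $\lim_{N\to\infty} F_N=\inf_\Pi\sP_0$. Up to normalization, $\inf_\Pi\sP_q$ is the limit free energy in an external cascade field with covariance $q$; see \cite[Section~8]{CM}. Our results concern the variational problem, and their proofs do not use these limits.

\subsection{Motivation and main results}
For $D=1$, Auffinger and W.-K.~Chen \cite{AC} proved that the Parisi functional is strictly convex in the law of the overlap, so that its minimizer is unique. For vector spins, H.-B.~Chen \cite{chen} raised the question of uniqueness and gave a partial answer. He wrote $\pi=\Psi\circ\alpha^{-1}$, with $\Psi$ a Lipschitz path and $\alpha$ a distribution function, and proved strict convexity in $\alpha$ for each fixed nondegenerate $\Psi$. This does not compare minimizers that lie on different curves $\Psi$. The obstacle is that a mixture of two totally ordered measures on $\S^D_+$ need not be totally ordered. Our first theorem answers the question in full.

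\begin{theorem}\label{t.unique}
For every $q\in\Pi$, and in particular for $q=0$, there is $\pi^\star\in\Pi$ such that
\[
\text{$\pi$ minimizes $\sP_q$ over $\Pi$}\quad\Longleftrightarrow\quad\nabla\xi\circ\pi=\nabla\xi\circ\pi^\star.
\]
If $\xi$ is strictly convex on $\S^D_+$, then $\sP_q$ has exactly one minimizer.
\end{theorem}

One cannot say more without strict convexity, because $\sP_q(\pi)$ depends on $\pi$ only through $\nabla\xi\circ\pi$ (see Lemma~\ref{l.xi}).

We deduce the theorem from a quantitative estimate. Let $V$ be the linear span of $\supp P_1-\supp P_1$, let $\Lambda$ be the orthogonal projection onto $V$, and set $\S_V=\{a\in\S^D:a=\Lambda a\Lambda\}$. We call $\pi\in\Pi$ \emph{compatible} if
\begin{equation}\label{e.compatible}
\text{there is $\mathsf m\in\conv\supp P_1$ such that $\pi(s)-\mathsf m\mathsf m^\tp\in\S_V$ for all $s\in(0,1]$.}
\end{equation}
If $P_1$ is not supported in an affine hyperplane, then every path is compatible.

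\begin{theorem}\label{t.stable}
For every $q\in\Pi$ and $R\geq1$, there is $C<\infty$ such that all compatible paths $\pi_0,\pi_1\cleq R\,\Id$ satisfy
\[
\int_0^1\Big(\xi(\pi_0)+\xi(\pi_1)-2\xi\Big(\frac{\pi_0+\pi_1}2\Big)\Big)\,\d s\leq C\Big(\sP_q(\pi_0)+\sP_q(\pi_1)-2\inf_\Pi\sP_q\Big)^{1/4}.
\]
\end{theorem}

For strongly convex $\xi$, the left side dominates a multiple of $\|\pi_0-\pi_1\|_{L^2}^2$. We do not claim that the exponent $1/4$ is optimal.

The formula of Panchenko \cite{pan.vec} has no correction term and instead fixes the self-overlap at some $z\in\S^D_+$. For $y\in\S^D$, let $\psi(r,y)$ be given by \eqref{e.psi} with $P_1$ replaced by $e^{y\cdot(\sigma\sigma^\tp-z)}\d P_1(\sigma)$, and put
\[
\sP^z_q(\pi)=\inf_{y\in\S^D}\Big\{-\frac12\psi(q+\nabla\xi\circ\pi,y)\Big\}+\frac12\int_0^1\theta(\pi(s))\,\d s.
\]
If $\pi(1)=z$, then $\sP^z_0(\pi)+\frac12\xi(z)$ is Panchenko's functional minimized over its Lagrange multipliers. The $L^1$ closure of the set of such paths is $\{\pi\in\Pi:\pi(1)\cleq z\}$.

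\begin{theorem}\label{t.constrained}
If $\sP^z_q$ is not identically $-\infty$, then Theorem~\ref{t.unique} holds with $\sP^z_q$ in place of $\sP_q$, and $\pi^\star$ can be chosen with $\pi^\star(1)\cleq z$.
\end{theorem}

\subsection{Discussion on applications}
The limit of the enriched free energy is known to be differentiable at uniformly increasing $q$ \cite[Section~8]{CM}. Uniqueness extends this to all of $\Pi$, including $q=0$.

\begin{corollary}\label{c.diff}
For every $q\in\Pi$, there is a minimizer $\pi_q$ of $\sP_q$ such that, as $q'\to q$ in $L^2$ along uniformly bounded paths in $\Pi$,
\[
\inf_\Pi\sP_{q'}=\inf_\Pi\sP_q-\frac12\int_0^1\pi_q\cdot(q'-q)\,\d s+o(\|q'-q\|_{L^2}).
\]
\end{corollary}

Uniqueness also forces $\nabla\xi\circ\pi^\star$ to have every symmetry of the model. For the Potts spin glass, the existence of a color-symmetric minimizer was shown in \cite{BS} for the balanced model and in \cite{chen.potts} for the corrected one; see also \cite{issa}. We prove in Corollary~\ref{c.potts} that $\sP_0$ has no other minimizer.

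\subsection{Related works}
The Parisi formula was proved in \cite{guerra,talagrand}, and for vector spins in \cite{pan.potts,pan.vec,CM}. Recent progress on the free energy without \ref{H3} is in \cite{ho,CHI}.

Besides \cite{AC,chen}, three earlier results on uniqueness are closest to ours. Chen and Issa \cite{CI} proved it for vector spins when $\xi$ is strictly convex and superlinear and the enrichment is uniformly increasing. They require in particular $q(t)-q(s)\cgeq c(t-s)\Id$ with $c>0$, and they point out that the original model $q=0$ is not covered. Chen, Issa and Mourrat \cite{CIM} proved uniqueness for convex multi-species models, by extending the functional to a convex one on all probability measures on $\R_+^D$. That extension uses the fact that $\psi$ is then a sum of one-dimensional terms, which fails for general vector spins. Issa \cite{issa} proved uniqueness among symmetric paths for permutation-invariant models in which $\xi$ depends only on diagonal entries.

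We borrow several ideas. The Parisi PDE for vector spins and the identities \eqref{e.LmH} come from \cite{chen}. The completion of a square in Proposition~\ref{p.variation} is an infinitesimal version of the stochastic control argument of \cite{AC,JT}. The regularization in Section~\ref{s.fixed}, a moving average with pinned boundary values, is the spatial coupling of coding theory \cite{KRU,YJNP}, where the shift of a monotone fixed point also plays the main role. The principle that monotone solutions are stable is classical for elliptic equations; see for instance \cite{AAC}.

\subsection{Organization}
Informally, a critical point satisfies $\pi=\nabla\psi(r)$ with $r=q+\nabla\xi\circ\pi$. In Section~\ref{s.PDE}, we show that the Hessian of $\psi$ is a multiplication operator $\cR$, which preserves $\S^D_+$, minus a nonnegative form. The same operator satisfies $\frac{\d}{\d s}\nabla\psi(r)=\cR\dot r$. A smooth critical point therefore solves $\dot r=\dot q+\nabla^2\xi\,\cR\dot r$. If $\dot q$ is positive definite, the Perron--Frobenius principle then makes it a nondegenerate local minimum.

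In Section~\ref{s.fixed}, we regularize the equation so that this reasoning applies to every solution. A continuation argument then shows that there is only one solution, and joins any given path to it while decreasing the regularized Parisi functional at a quantified rate. Section~\ref{s.main} removes the regularization and proves the main results. Section~\ref{s.potts} is devoted to the Potts model.

\section{Parisi PDE}\label{s.PDE}

\subsection{Preliminaries}\label{s.prelim}
We use two standard facts about cascades. The first is the recursive computation \eqref{e.cascade} below. The second is the bound \cite[Proposition~5.1]{CM}
\begin{equation}\label{e.lip}
|\psi(r,y)-\psi(r',y)|\leq\|r-r'\|_{L^1},\qquad r,r'\in\Pi,\ y\in\S^D.
\end{equation}

Let $\cZ=\conv\{\sigma\sigma^\tp:\sigma\in\supp P_1\}$. We treat two cases at once.
\begin{itemize}
\item In the \emph{free case}, we set $\cY=\{0\}$, $z=0$ and $\iota=1$. Compatibility is defined by \eqref{e.compatible}.
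\item In the \emph{constrained case}, $z$ is in the relative interior of $\cZ$, and we set $\cY=\operatorname{span}(\cZ-\cZ)$ and $\iota=0$. A path $\pi$ is now called compatible if $\pi(s)-z\in\S_V$ for all $s\in(0,1]$.
\end{itemize}
Let $\Pi_\star$ be the set of compatible paths with $\tr\pi(1)\leq1$ and, in the constrained case, $\pi(1)\cleq z$. By Helly's theorem, $\Pi_\star$ is compact in $L^1$ and in $L^2$. Define
\[
\varphi(r)=\max_{y\in\cY}\psi(r,y),\qquad\sJ(\pi)=\varphi(q+\nabla\xi\circ\pi)-\int_0^1\theta(\pi(s))\,\d s.
\]
The maximum is attained, and the maximizers stay bounded when $r$ does. This follows from \eqref{e.lip}, since $\psi(0,y)=-2\log\int e^{y\cdot(\sigma\sigma^\tp-z)}\d P_1$ tends to $-\infty$ as $|y|\to\infty$ in $\cY$. In the free case, $\sJ=-2\sP_q$. In the constrained case, $\sJ=-2\sP^z_q$, because $y\cdot(\sigma\sigma^\tp-z)$ vanishes on $\supp P_1$ for $y\perp\cY$. By \eqref{e.lip}, $\varphi$ is Lipschitz in $L^1$, and so is $\sJ$ on uniformly bounded sets of paths.

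We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2([0,1];\S^D)$. An element $a$ of $\cX_n=(\S^D)^n$ is identified with the function equal to $a_k$ on $(\frac{k-1}n,\frac kn]$, and inequalities in $\cX_n$ are meant coordinate-wise. With $a_0=0$, set
\[
\Delta a_k=a_k-a_{k-1},\qquad\bar a_k=\frac1n\sum_{j=k}^na_j,\qquad\cU_n=\{r\in\cX_n:\Delta r_k\in\S^D_{++}\text{ for all }k\}.
\]
A linear map on $\S^D$ or on $\cX_n$ is called \emph{monotone} if it preserves $\cleq$.

\subsection{PDE for discrete paths}
Fix $\Theta<\infty$, $r\in\cU_n$ and $y\in\cY$, with $\tr r_n\leq\Theta$ and $|y|\leq\Theta$. In this section, the constants $0<c<C<\infty$ may depend on $D,P_1,z,\Theta$ but not on $n$.

It is convenient to move the covariance and the cascade parameter in turns. Cut $[0,2n]$ into the intervals $I_k=[2k-2,2k-1]$ and $J_k=[2k-1,2k]$. On $I_k$, let $\sr$ go affinely from $r_{k-1}$ to $r_k$, and let $\alpha=\frac{k-1}n$. On $J_k$, let $\sr=r_k$, and let $\alpha$ go affinely from $\frac{k-1}n$ to $\frac kn$. Set
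\[
\Phi(2n,x)=\log\int\exp\Big(x\cdot\sigma-\frac12r_n\cdot\sigma\sigma^\tp+y\cdot(\sigma\sigma^\tp-z)\Big)\,\d P_1(\sigma),
\]
and let $\la\cdot\ra_x$ and $\Var_x$ be the mean and variance under the associated Gibbs measure on $\sigma$. Going backwards, set $\Phi(s,\cdot)=\Phi(2k,\cdot)$ on $J_k$ and
\[
\Phi(s,x)=\frac1\alpha\log\E\exp\Big(\alpha\,\Phi\big(2k,x+\sqrt{r_k-\sr(s)}\,g\big)\Big)\quad\text{on }I_k.
\]
Here $g$ is a standard Gaussian vector, and the right side is the plain expectation of $\Phi$ when $\alpha=0$. The cascade computation (\cite[Theorem~2.9]{pan}, \cite[Lemmas~2.5 and~2.6]{chen}) states that
\begin{equation}\label{e.cascade}
\psi(r,y)=-2\Phi(0,0).
\end{equation}

The function $\Phi$ is smooth in $(x,r,y)$, and its derivatives of positive order are bounded in $x$. Indeed, at $s=2n$ they are cumulants of bounded variables, and the property passes through each step of the recursion by Gaussian integration by parts. These derivatives are continuous and piecewise smooth in $s$. With $m=\nabla\Phi$ and $H=\nabla^2\Phi$, the Cole--Hopf transformation gives, on each $I_k$ and $J_k$,
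\begin{equation}\label{e.PDE}
\partial_s\Phi+\frac12\dot\sr\cdot(H+\alpha\,mm^\tp)=0.
\end{equation}
Let $X$ solve $\d X_s=\alpha\dot\sr\,m(s,X_s)\,\d s+\sqrt{\dot\sr}\,\d W_s$ with $X_0=0$, where $W$ is a Brownian motion. The associated operator is $\cL=\partial_s+\frac12\dot\sr\cdot\nabla^2+\alpha(\dot\sr m)\cdot\nabla$. Differentiating \eqref{e.PDE} gives
\begin{equation}\label{e.LmH}
\cL m=0,\qquad\cL H=-\alpha H\dot\sr H,\qquad\cL(mm^\tp)=H\dot\sr H.
\end{equation}
Inside expectations, functions of $(s,x)$ are evaluated at $(s,X_s)$. Define $m_\circ=m(0,0)$ and
\[
Q_k=\E[mm^\tp](2k),\qquad\cR(s)a=\E[HaH](s),\qquad\cR_k=\int_{I_k}\cR(s)\,\d s,
\]
where $a\in\S^D$. The maps $\cR(s)$ and $\cR_k$ are self-adjoint and monotone on $\S^D$. We write $\cR$ for the operator $(\cR w)_k=\cR_kw_k$ on $\cX_n$.

\begin{lemma}\label{l.bounds}
The following holds.
\begin{enumerate}
\item\label{i.mH} $m\in\conv\supp P_1$ and $0\cleq H\cleq\Lambda$ everywhere.
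\item\label{i.Q} $\Delta Q_k\cgeq\cR_k\Delta r_k$. Both $Q_k-m_\circ m_\circ^\tp$ and $\E\la\sigma\sigma^\tp\ra_{X_{2n}}-Q_k$ belong to $\S_V\cap\S^D_+$.
\item\label{i.var} Let $\bar P_1$ be $P_1$ normalized to have mass one, and let $\lambda=e^{-2|X_{2n}|}$. Then $\E\lambda^{-2}\leq C$, and $\Var_{X_{2n}}(f)\geq c\lambda\Var_{\bar P_1}(f)$ for every bounded $f$.
\item\label{i.R} $c|\Lambda a\Lambda|^2\leq a\cdot\cR(s)a\leq|\Lambda a\Lambda|^2$ and $|\dot\cR(s)a|\leq C|\dot\sr(s)|\,|\Lambda a\Lambda|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start the diffusion from an arbitrary point $(s,x)$. Since $\cL m=0$, we have $m(s,x)=\E\la\sigma\ra_{X_{2n}}\in\conv\supp P_1$, and thus $H\in\S_V$. Since $\cL H\cleq0$ and $H(2n,\cdot)$ is a covariance matrix, $H\cgeq0$. Since $\cL(H+\alpha mm^\tp)=\dot\alpha\,mm^\tp\cgeq0$, we get $H(s,x)\cleq\E\la\sigma\sigma^\tp\ra_{X_{2n}}\cleq\Id$. This proves part~\eqref{i.mH}. Part~\eqref{i.Q} follows from $\frac{\d}{\d s}\E[mm^\tp]=\cR(s)\dot\sr$ and $\la\sigma\sigma^\tp\ra_x=(H+mm^\tp)(2n,x)$.

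The density of $\la\cdot\ra_x$ with respect to $\bar P_1$ is at least $ce^{-2|x|}$. Also, $X_{2n}$ is a centered Gaussian vector with covariance $r_n$ plus a drift of norm at most $\Theta$. This gives part~\eqref{i.var}.

The covariance of $\sigma$ under $\bar P_1$ dominates $c\Lambda$. Let $(\mathcal F_s)$ be the filtration of $W$. As $\cL H\cleq0$, part~\eqref{i.var} yields
\[
H(s,X_s)\cgeq\E[H(2n,X_{2n})\,|\,\mathcal F_s]\cgeq c\,\E[\lambda\,|\,\mathcal F_s]\,\Lambda.
\]
Hence $a\cdot\cR(s)a=\E\tr(aHaH)\geq c(\E\lambda)^2|\Lambda a\Lambda|^2$, and $\E\lambda\geq c$ by Jensen's inequality. The upper bound follows from part~\eqref{i.mH}. Next, differentiating the equation for $H$ gives $|\cL\nabla H|\leq C|\dot\sr|\,|\nabla H|$. Since $\int|\dot\sr|\leq\Theta$, Gr\"onwall's lemma gives $|\nabla H|\leq C$. It\^o's formula for $HaH=H\Lambda a\Lambda H$ then bounds $\dot\cR$.
\end{proof}

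\subsection{Second variation}
Let $w\in\cX_n$ and $\eta\in\cY$, and replace $(r,y)$ by $(r+\tau w,y+\tau\eta)$. Let $\sw$ be the interpolation of $w$ on $[0,2n]$ defined in the same way as $\sr$, so that $\sw(0)=0$. Put $f(\sigma)=\eta\cdot(\sigma\sigma^\tp-z)$ and
\[
U=\partial_\tau\Phi+\frac12\sw\cdot(H+\alpha\,mm^\tp),\qquad Z_s=-\int_0^s\sw(t)\,m(t,X_t)\,\d\alpha(t).
\]

\begin{proposition}\label{p.variation}
At $\tau=0$, we have $\partial_\tau\psi=\la Q,w\ra-2\E\la f\ra_{X_{2n}}$ and
\begin{equation}\label{e.second}
\begin{split}
\partial_\tau^2\psi=\frac1n\sum_{k=1}^nw_k\cdot\cR(2k)w_k&-2\,\E\Var_{X_{2n}}(f+Z_{2n}\cdot\sigma)\\
&-2\,\E\int_0^{2n}\alpha\,\big|\sqrt{\dot\sr}\,(\nabla U+HZ)\big|^2\,\d s,
\end{split}
\end{equation}
where the variance is over $\sigma$ only. If $\eta=0$, then $|\partial_\tau^2\psi|\leq C\|w\|^2$.
\end{proposition}

\begin{proof}
Differentiating \eqref{e.PDE} in $\tau$ gives $\cL\partial_\tau\Phi=-\frac12\dot\sw\cdot(H+\alpha mm^\tp)$. Together with \eqref{e.LmH}, this yields
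\begin{equation}\label{e.LU}
\cL U=\frac12\dot\alpha\,m\cdot\sw m,\qquad\cL\nabla U=\dot\alpha\,H\sw m-\alpha H\dot\sr\nabla U.
\end{equation}
We have $U(2n,x)=\la f\ra_x$ and $U(0,\cdot)=\partial_\tau\Phi(0,\cdot)$. It\^o's formula and \eqref{e.cascade} give the first variation.

Consider the operator $\cD=\partial_\tau+\frac12\sw\cdot\nabla^2+\alpha(\sw m)\cdot\nabla$. It satisfies
\[
\cD m=\nabla U,\qquad\cD\Big(\frac12m\cdot\sw m\Big)=m\cdot\sw\nabla U+\frac12\tr(\sw H\sw H).
\]
In the commutator $\cL\cD-\cD\cL$, the second-order terms cancel. Indeed, $\partial_\tau\dot\sr=\dot\sw$, and $\tr(\dot\sr H\sw a)=\tr(\sw H\dot\sr a)$ for symmetric $a$. What remains is
\[
\cL\cD-\cD\cL=\big(\cL(\alpha\sw m)-\cD(\alpha\dot\sr m)\big)\cdot\nabla=(\dot\alpha\,\sw m-\alpha\dot\sr\nabla U)\cdot\nabla.
\]
Applying this to $U$, we obtain
\begin{equation}\label{e.LDU}
\cL\cD U=\dot\alpha\Big(2m\cdot\sw\nabla U+\frac12\tr(\sw H\sw H)\Big)-\alpha\nabla U\cdot\dot\sr\nabla U.
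\end{equation}
At $s=0$, we have $\cD U=\partial_\tau^2\Phi$. At $s=2n$, we have $\alpha=1$ and
\[
e^\Phi(\cD U+U^2)=\Big(\partial_\tau+\frac12w_n\cdot\nabla^2\Big)(e^\Phi U)=e^\Phi\la f^2\ra_x.
\]
So $\cD U(2n,x)=\Var_x(f)$. Moreover, $\nabla U(2n,x)$ is the covariance of $f$ and $\sigma$.

Now let $\Gamma_s=\cD U+2Z_s\cdot\nabla U+Z_s\cdot HZ_s$, evaluated at $(s,X_s)$. Then $\Gamma_0=\partial_\tau^2\Phi(0,0)$ and $\Gamma_{2n}=\Var_{X_{2n}}(f+Z_{2n}\cdot\sigma)$. The process $Z$ has finite variation. By \eqref{e.LmH}, \eqref{e.LU} and \eqref{e.LDU}, the drift of $\Gamma$ is
\[
\frac12\dot\alpha\tr(\sw H\sw H)-\alpha(\nabla U+HZ)\cdot\dot\sr(\nabla U+HZ).
\]
All integrands are bounded, so we may take expectations. Since $\dot\alpha=\frac1n$, $\sw=w_k$ and $\cR(s)=\cR(2k)$ on $J_k$, we get \eqref{e.second}.

Finally, $|Z|\leq\|w\|_{L^1}$. If $\eta=0$, then $\nabla U(2n,\cdot)=0$, so \eqref{e.LU} and Gr\"onwall's lemma give $|\nabla U|\leq C\|w\|_{L^1}$. The last claim follows.
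\end{proof}

Taking $w=0$ in \eqref{e.second} shows that the Hessian of $\psi(r,\cdot)$ is negative definite on $\cY$. Hence the maximizer $y(r)$ in the definition of $\varphi$ is unique, and it is smooth in $r\in\cU_n$. From now on, $Q$, $\cR$ and $m_\circ$ are computed at $y=y(r)$. We set
\[
\cK(w)=\sum_{k=1}^n\big|(\cR_k\bar w_k)\sqrt{\Delta r_k}\big|^2+\iota\,|\Lambda\bar w_1m_\circ|^2.
\]

\begin{proposition}\label{p.hessian}
The function $\varphi$ is smooth on $\cU_n$, and its gradient for $\la\cdot,\cdot\ra$ is $\nabla\varphi(r)=Q\in\Pi_\star$. If $\tr r_n\leq\Theta$, then its Hessian $A$ at $r$ satisfies $|\la w,Aw\ra|\leq C\|w\|^2$ and
\begin{equation}\label{e.hessian}
\la w,Aw\ra\leq\la w,\cR w\ra+C\max_k|\Delta r_k|\,\|w\|^2-c\,\cK(w).
\end{equation}
\end{proposition}

\begin{proof}
The first variation gives $\nabla\varphi=Q$. In the constrained case, it also shows that $\E\la\sigma\sigma^\tp\ra_{X_{2n}}-z$, which lies in $\cY$, is orthogonal to $\cY$ and hence zero. So $Q\in\Pi_\star$ in both cases, by Lemma~\ref{l.bounds}.

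Next, $\la w,Aw\ra$ is the maximum of \eqref{e.second} over $\eta\in\cY$. The choice $\eta=0$ shows that it is at least $-C\|w\|^2$. By Lemma~\ref{l.bounds}\eqref{i.R}, the first term of \eqref{e.second} is at most $\|w\|^2$, and it is within $C\max_k|\Delta r_k|\,\|w\|^2$ of $\la w,\cR w\ra$. It remains to show that, for every $\eta$,
\begin{equation}\label{e.Kbound}
\E\Var_{X_{2n}}(f+Z_{2n}\cdot\sigma)\geq c\,\cK(w).
\end{equation}

Choose a deterministic $e_f\in V$ such that $f-e_f\cdot\sigma$ is uncorrelated with $\sigma$ under $\bar P_1$. In the free case, $e_f=0$. Let $Y=\Lambda Z_{2n}+e_f$. By Lemma~\ref{l.bounds}\eqref{i.var} and H\"older's inequality, the left side of \eqref{e.Kbound} is at least
\[
c\,\E[\lambda|Y|^2]\geq c\,(\E\lambda^{-2})^{-1/2}\,\|Y\|_{L^{4/3}(\Omega)}^2\geq c\,\|Y\|_{L^{4/3}(\Omega)}^2.
\]
Since $\d m(s,X_s)=H\sqrt{\dot\sr}\,\d W_s$, integration by parts gives
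\[
Y=e_f-\Lambda\bar w_1m_\circ-M,\qquad M=\sum_{k=1}^n\int_{I_k}\Lambda\bar w_kH\sqrt{\Delta r_k}\,\d W_s.
\]
Thus $\|Y\|_{L^{4/3}(\Omega)}\geq|\E Y|\geq\iota|\Lambda\bar w_1m_\circ|$ and $2\|Y\|_{L^{4/3}(\Omega)}\geq\|M\|_{L^{4/3}(\Omega)}$. We apply the Doob and Burkholder--Davis--Gundy inequalities, then the bound $0\cleq H\cleq\Lambda$, and then Jensen's inequality:
\[
\|M\|_{L^{4/3}(\Omega)}\geq c\,\E\Big(\sum_k\int_{I_k}\big|H\bar w_kH\sqrt{\Delta r_k}\big|^2\d s\Big)^{1/2}\geq c\Big(\sum_k\big|(\cR_k\bar w_k)\sqrt{\Delta r_k}\big|^2\Big)^{1/2}.
\]
This proves \eqref{e.Kbound}.
\end{proof}

\subsection{Coercivity}
The form $\cK$ gives little control in directions where $r$ barely increases. We complement it with the self-adjoint monotone operator
\[
(\cN w)_k=\frac1n(\Delta r_k)^{-1/2}\,w_k\,(\Delta r_k)^{-1/2}.
\]
It satisfies
\begin{equation}\label{e.N}
(\cN\Delta r)_k=\frac1n\Id,\qquad\la w,\cN w\ra=\frac1{n^2}\sum_k\big|(\Delta r_k)^{-1/4}w_k(\Delta r_k)^{-1/4}\big|^2\geq\frac{\|w\|^2}{n\max_k|\Delta r_k|}.
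\end{equation}

\begin{lemma}\label{l.coercive}
Let $\pi\in\cX_n\cap\Pi$ be compatible, with $\tr\pi_n\leq\Theta$. For all $w\in\cX_n$ and $\eps\in(0,1]$,
\[
\la w,Q-\pi\ra^2\leq C\eps^{-1/2}\big(\cK(w)+\eps\la w,\cN w\ra\big).
\]
\end{lemma}

\begin{proof}
Let $E_k=\bar w_k\cdot\cR_k\bar w_k$ and $E_{n+1}=0$. We have $\bar w_{k+1}=\bar w_k-w_k/n$, and $\cR_k$ is nonnegative as a quadratic form. Hence
\[
E_k\leq\bar w_{k+1}\cdot\cR_k\bar w_{k+1}+\frac2n\,w_k\cdot\cR_k\bar w_k.
\]
By Lemma~\ref{l.bounds}\eqref{i.R}, the first term on the right is at most $(1+C|\Delta r_k|+C|\Delta r_{k+1}|)E_{k+1}$ for $k<n$, and it vanishes for $k=n$. Iterating and using $\sum_k|\Delta r_k|\leq\Theta$, we get
\[
\max_k|\Lambda\bar w_k\Lambda|^2\leq C\max_kE_k\leq\frac Cn\sum_k|w_k\cdot\cR_k\bar w_k|.
\]
For $a\in\S^D$ and $b\in\S^D_{++}$, we have $|b^{1/4}ab^{1/4}|\leq|a\sqrt b|$, as one sees by diagonalizing $b$. We use this with $a=\cR_k\bar w_k$ and $b=\Delta r_k$. The Cauchy--Schwarz inequality then gives
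\begin{equation}\label{e.tail}
\max_k|\Lambda\bar w_k\Lambda|^2\leq C\,\cK(w)^{1/2}\la w,\cN w\ra^{1/2}\leq C\eps^{-1/2}\big(\cK(w)+\eps\la w,\cN w\ra\big).
\end{equation}

Summation by parts gives $\la w,Q-\pi\ra=\sum_k\bar w_k\cdot\Delta(Q-\pi)_k$. The norms of the increments $\Delta(Q-\pi)_k$ have sum at most $C$. By compatibility, these increments lie in $\S_V$ for $k\geq2$, and also for $k=1$ in the constrained case. In the free case, take $\mathsf m$ from \eqref{e.compatible} and let $e=m_\circ-\mathsf m\in V$. Then $Q_1-\pi_1$ is the sum of $em_\circ^\tp+m_\circ e^\tp$ and an element of $\S_V$. In both cases,
\[
|\la w,Q-\pi\ra|\leq C\max_k|\Lambda\bar w_k\Lambda|+C\iota|\Lambda\bar w_1m_\circ|.
\]
Together with \eqref{e.tail}, this proves the lemma.
\end{proof}

\section{A regularized critical point equation}\label{s.fixed}

Fix $q\in\Pi$, $R\geq1$ and $\eps\in(0,1]$. From here on, $c$ and $C$ may depend on $D,P_1,z,\xi,q,R$, but not on $\eps$ or $n$. Constants written $C_\eps$ may also depend on $\eps$.

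\subsection{The equation}
Let $\chi$ be a smooth probability density on $\S^D$ with compact support in $\S^D_+$. For $a\in\S^D$, set $\xi_\eps(a)=\int\xi(a+\eps b)\chi(b)\,\d b$, and let $\theta_\eps(a)=a\cdot\nabla\xi_\eps(a)-\xi_\eps(a)$. The function $\xi_\eps$ is smooth and satisfies \ref{H2} and \ref{H3}. At each point of $\S^D_+$, its Hessian is therefore a monotone map on $\S^D$ and a nonnegative quadratic form. On $\{0\cleq a\cleq R\,\Id\}$,
\[
|\xi_\eps-\xi|+|\nabla\xi_\eps-\nabla\xi|\leq C\eps,\qquad|\nabla^2\xi_\eps|\leq C,\qquad|\nabla^3\xi_\eps|\leq C_\eps.
\]

Let $\ell=\lceil n^{2/3}\rceil$, so that $\ell/n\to0$ and $n/\ell^2\to0$. The moving average on $\cX_n$ and its adjoint are
\[
(Sa)_k=\frac1\ell\sum_{j=0}^{\ell-1}a_{k-j},\qquad(S^*a)_k=\frac1\ell\sum_{j=0}^{\ell-1}a_{k+j},
\]
where $a_j=0$ for $j\notin\{1,\dots,n\}$. Both are monotone, and $\Delta S=S\Delta$. Set $\gamma_k=\frac R\ell(k+\ell-1-n)_+\Id$. For $u\in\cX_n$, define
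\[
p(u)=S^*u+\gamma,\qquad\rho(u)_k=q\Big(\frac kn\Big)+\frac{\eps k}n\Id+\nabla\xi_\eps(p(u)_k),\qquad r(u)=S\rho(u).
\]
In other words, $p(u)$ is the forward moving average of $u$, after $u$ is extended by $R\,\Id$ beyond the index $n$.

Let $\cC=\{u\in\cX_n:0\cleq u_1\cleq\dots\cleq u_n\cleq R\,\Id\}$. If $u\in\cC$, then $p(u)\in\cC$ and $\Delta\rho(u)_k\cgeq\frac\eps n\Id$. Since $\Delta r(u)_k=(\rho(u)_k-\rho(u)_{k-\ell})/\ell$, we get
\begin{equation}\label{e.r}
r(u)\in\cU_n,\qquad\tr r(u)_n\leq C,\qquad|\Delta r(u)_k|\leq C/\ell.
\end{equation}
So Section~\ref{s.PDE} applies to $r(u)$, with $\Theta$ independent of $\eps$ and $n$. The regularized functional is
\[
\cE(u)=\varphi(r(u))+\la\gamma,\rho(u)\ra-\frac1n\sum_{k=1}^n\theta_\eps(p(u)_k).
\]
Averaging over $\ell$ sites moves a bounded increasing path by at most $C\ell/n$ in $L^1$. Hence
\begin{equation}\label{e.approx}
\|p(u)-u\|_{L^1}\leq C\ell/n,\qquad|\cE(u)-\sJ(u)|\leq C(\eps+\ell/n),\qquad u\in\cC.
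\end{equation}

Given $\pi\in\cC$ and $t\in[0,1]$, we study the equation
\begin{equation}\label{e.fixed}
u=t\,\nabla\varphi(r(u))+(1-t)\pi
\end{equation}
on the open set $\{u:r(u)\in\cU_n\}$, which contains $\cC$. Since $\nabla\varphi$ takes values in $\Pi_\star$ and $R\geq1$, every solution lies in $\cC$.

\subsection{Stability of solutions}
We need the following form of the Perron--Frobenius principle.

\begin{lemma}\label{l.PF}
Let $\Xi$ and $B$ be self-adjoint monotone operators on $\cX_n$, with $\Xi$ nonnegative as a quadratic form. Suppose that $\Xi B\omega\cleq\omega$ for some $\omega\in(\S^D_{++})^n$. Then $\la\Xi a,B\Xi a\ra\leq\la a,\Xi a\ra$ for all $a\in\cX_n$.
\end{lemma}

\begin{proof}
Each $a\in\cX_n$ satisfies $-\kappa\omega\cleq a\cleq\kappa\omega$ for some $\kappa>0$, and then so does $(\Xi B)^ja$ for every $j$. Thus $\Xi B$ has spectral radius at most one. The self-adjoint operator $\Xi^{1/2}B\,\Xi^{1/2}$ has the same eigenvalues. It remains to evaluate its quadratic form at $\Xi^{1/2}a$.
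\end{proof}

At $u\in\cC$, define $(\Xi a)_k=\nabla^2\xi_\eps(p(u)_k)a_k$. The differential of $r$ at $u$ is $S\,\Xi S^*$. The objects $Q,A,\cR,\cK,\cN$ are taken at $r(u)$.

\begin{proposition}\label{p.stable}
There is $n_0$, depending on $\eps$ but not on $\pi$ or $t$, such that the following holds for $n\geq n_0$. If $u$ solves \eqref{e.fixed}, $h\in\cX_n$ and $w=S\,\Xi S^*h$, then
\[
\la h,w\ra-t\la w,Aw\ra\geq c\big(t\,\cK(w)+\eps\la w,\cN w\ra\big).
\]
\end{proposition}

\begin{proof}
We apply Lemma~\ref{l.PF} with $\omega=\Delta\rho(u)$, for which $S\omega=\Delta r(u)$. By \eqref{e.fixed} and Lemma~\ref{l.bounds}\eqref{i.Q},
\[
\Delta u\cgeq t\Delta Q\cgeq t\cR S\omega.
\]
Write $p_k=p(u)_k$ for $1\leq k\leq n$, and set $p_0=\frac1\ell\sum_{j=1}^{\ell-1}u_j\cgeq0$. For $1\leq k\leq n$, we have $p_k-p_{k-1}\cgeq(S^*\Delta u)_k$ and $|p_k-p_{k-1}|\leq C/\ell$. By Taylor's formula,
\[
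\omega_k\cgeq\frac\eps n\Id+\nabla\xi_\eps(p_k)-\nabla\xi_\eps(p_{k-1})\cgeq\Big(\frac\eps n-\frac{C_\eps}{\ell^2}\Big)\Id+(\Xi S^*\Delta u)_k.
\]
For $k=1$, the first inequality uses $\nabla\xi_\eps(p_0)\cgeq0$. Since $n/\ell^2\to0$, for large $n$ we obtain
\[
\omega_k\cgeq\frac\eps{2n}\Id+t(\Xi S^*\cR S\omega)_k.
\]
On the other hand, \eqref{e.N} gives $(\Xi S^*\cN S\omega)_k\cleq\frac Cn\Id$. So there is $c_1>0$, independent of $\eps$ and $n$, such that $B=S^*(t\cR+c_1\eps\cN)S$ satisfies $\Xi B\omega\cleq\omega$. Lemma~\ref{l.PF} with $a=S^*h$ yields
\[
t\la w,\cR w\ra+c_1\eps\la w,\cN w\ra\leq\la h,w\ra.
\]
We combine this with \eqref{e.hessian}. By \eqref{e.r} and \eqref{e.N}, the error term in \eqref{e.hessian} is at most $Cn\ell^{-2}\la w,\cN w\ra$. For large $n$, this is at most $\frac12c_1\eps\la w,\cN w\ra$.
\end{proof}

\subsection{Uniqueness and monotonicity}
Let $\sB_\eps(a,b)=\xi_\eps(a)-\xi_\eps(b)-\nabla\xi_\eps(b)\cdot(a-b)$. This quantity is nonnegative for $a,b\in\S^D_+$.

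\begin{proposition}\label{p.homotopy}
For $n\geq n_0$, there is $u^\star\in\cC\cap\Pi_\star$ such that $\cE(u^\star)\geq\cE(\pi)$ for every $\pi\in\cC$. Moreover, every compatible $\pi\in\cC$ satisfies
\begin{equation}\label{e.gain}
\Big(\int_0^1\sB_\eps\big(p(\pi),p(u^\star)\big)\,\d s\Big)^2\leq C\eps^{-1/2}\big(\cE(u^\star)-\cE(\pi)\big).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1.} Fix $\pi\in\cC$. We show that \eqref{e.fixed} has exactly one solution for each $t\in[0,1]$. The linearization at a solution is $h\mapsto h-tAw$, where $w=S\,\Xi S^*h$. If $h=tAw$, then Proposition~\ref{p.stable} gives $\la w,\cN w\ra=0$. Hence $w=0$, and so $h=0$.

By the implicit function theorem, the set of solutions $(t,u)$ is locally a smooth graph over $t$. This set is a closed subset of $[0,1]\times\cC$, so it is compact. The number of solutions is therefore locally constant in $t\in[0,1]$, and it equals one at $t=0$. We obtain a unique solution $u^t$, which is smooth in $t$, with $u^0=\pi$.

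At $t=1$, the equation does not involve $\pi$. Thus $u^\star=u^1$ is the same for all $\pi$. It lies in $\Pi_\star$ because it is a value of $\nabla\varphi$.

\textit{Step 2.} Let $h=\partial_tu^t$. Then $\partial_t\rho(u^t)=v:=\Xi S^*h$ and $\partial_tr(u^t)=w:=Sv$. Differentiating \eqref{e.fixed} gives $h=tAw+Q-\pi$. By Proposition~\ref{p.stable},
\begin{equation}\label{e.G}
G(t):=\la w,Q-\pi\ra=\la h,w\ra-t\la w,Aw\ra\geq ct\big(\cK(w)+\eps\la w,\cN w\ra\big)\geq0.
\end{equation}
Since $\partial_t\theta_\eps(p(u^t)_k)=p(u^t)_k\cdot v_k$, we have
\[
\frac{\d}{\d t}\cE(u^t)=\la Q,w\ra+\la\gamma-p(u^t),v\ra=\la Q-u^t,w\ra=(1-t)G(t).
\]
In particular, $\cE(u^\star)\geq\cE(\pi)$.

\textit{Step 3.} Suppose that $\pi$ is compatible. Lemma~\ref{l.coercive} and \eqref{e.G} give $G\geq ct\sqrt\eps\,G^2$. Hence $tG(t)\leq L:=C\eps^{-1/2}$. The function $b(t)=\int_0^1\sB_\eps(p(\pi),p(u^t))\,\d s$ satisfies $b(0)=0$ and
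\[
b'(t)=\la v,p(u^t)-p(\pi)\ra=\la w,u^t-\pi\ra=tG(t)\in[0,L].
\]
Consequently $b(1)\leq L$ and $b(t)\geq(b(1)-L(1-t))_+$. As $G\geq b'$, we conclude that
\[
\cE(u^\star)-\cE(\pi)\geq\int_0^1(1-t)b'(t)\,\d t=\int_0^1b(t)\,\d t\geq\frac{b(1)^2}{2L}.\qedhere
\]
\end{proof}

\section{Proofs of main results}\label{s.main}

Until the proof of Theorem~\ref{t.constrained}, we remain in one of the two cases of Section~\ref{s.prelim}.

\begin{proposition}\label{p.main}
The supremum of $\sJ$ over $\Pi$ is attained in $\Pi_\star$. For compatible $\pi_0,\pi_1\cleq R\,\Id$, with $\delta=2\sup_\Pi\sJ-\sJ(\pi_0)-\sJ(\pi_1)$, we have
\begin{equation}\label{e.gap}
\int_0^1\Big(\xi(\pi_0)+\xi(\pi_1)-2\xi\Big(\frac{\pi_0+\pi_1}2\Big)\Big)\,\d s\leq C\delta^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\pi\in\Pi$, and choose $R\geq1$ with $\pi\cleq R\,\Id$. Define $\pi^n\in\cC$ by $\pi^n_k=\pi(k/n)$. Then $\|\pi^n-\pi\|_{L^1}\leq C/n$, and $\pi^n$ is compatible if $\pi$ is. By \eqref{e.approx} and Proposition~\ref{p.homotopy},
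\[
\sJ(\pi)\leq\cE(u^\star)+C(\eps+\ell/n)\leq\sup_{\Pi_\star}\sJ+C(\eps+\ell/n).
\]
Let $n\to\infty$ and then $\eps\to0$. The first claim follows because $\Pi_\star$ is compact.

For $a_0,a_1,a\in\S^D_+$, the inequality $\sB_\eps(\frac{a_0+a_1}2,a)\geq0$ can be rewritten as
\[
\xi_\eps(a_0)+\xi_\eps(a_1)-2\xi_\eps\Big(\frac{a_0+a_1}2\Big)\leq\sB_\eps(a_0,a)+\sB_\eps(a_1,a).
\]
We apply this pointwise with $a_i=p(\pi_i^n)$ and $a=p(u^\star)$. Here it matters that the same $u^\star$ serves for both paths. By \eqref{e.approx}, we have $\cE(u^\star)-\cE(\pi_i^n)\leq\delta+C(\eps+\ell/n)$. Using \eqref{e.gain} and letting $n\to\infty$, we bound the left side of \eqref{e.gap} by
\[
C\eps+C\eps^{-1/4}(\delta+\eps)^{1/2}.
\]
If $0<\delta\leq1$, take $\eps=\delta$. If $\delta=0$, let $\eps\to0$. If $\delta>1$, use that the left side of \eqref{e.gap} is at most $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.stable}]
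This is Proposition~\ref{p.main} in the free case.
\end{proof}

To pass to maximizers that may not be compatible, we need three lemmas.

\begin{lemma}\label{l.xi}
Let $0\cleq a,b\cleq R\,\Id$ and $\beta=(b-a)\cdot(\nabla\xi(b)-\nabla\xi(a))$. Then
\[
|\nabla\xi(b)-\nabla\xi(a)|^2\leq C\beta,\qquad0\leq\theta(b)-\theta(a)-a\cdot(\nabla\xi(b)-\nabla\xi(a))\leq\beta.
\]
In particular, if $\xi$ is affine on the segment $[a,b]$, then $\nabla\xi(a)=\nabla\xi(b)$. If $\nabla\xi(a)=\nabla\xi(b)$, then $\theta(a)=\theta(b)$.
\end{lemma}

\begin{proof}
We have $\nabla\xi_\eps(b)-\nabla\xi_\eps(a)=\bar\Xi(b-a)$, where the averaged Hessian $\bar\Xi$ is self-adjoint with spectrum in $[0,C]$. This gives the first inequality for $\xi_\eps$, and we let $\eps\to0$. The middle term of the second inequality equals $\xi(a)-\xi(b)-\nabla\xi(b)\cdot(a-b)$. It is nonnegative by convexity, and so is the same expression with $a$ and $b$ exchanged. The two add up to $\beta$. Finally, $\beta=0$ if $\xi$ is affine on $[a,b]$.
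\end{proof}

\begin{lemma}\label{l.taylor}
For each $r\in\Pi$, there is a unique $Q_r\in\Pi_\star$ such that
\[
|\varphi(r')-\varphi(r)-\la Q_r,r'-r\ra|\leq C\|r'-r\|^2,\qquad r'\in\Pi,
\]
with $C$ depending on $r$ and $r'$ only through a bound on $r(1)$ and $r'(1)$. The map $r\mapsto Q_r$ is continuous in $L^2$ on uniformly bounded sets.
\end{lemma}

\begin{proof}
Approximate $r$ by the element of $\cU_n$ with coordinates $r(k/n)+kn^{-2}\Id$, and do the same for $r'$. Since $\cU_n$ is convex, Proposition~\ref{p.hessian} gives the inequality for the approximations. By compactness, the gradients at the approximations of $r$ converge along a subsequence to some $Q_r\in\Pi_\star$. Taking $r'=r+\tau\kappa$ with $\tau\searrow0$ determines $\la Q_r,\kappa\ra$ for every $\kappa\in\Pi$. As $\Pi$ spans a dense subspace of $L^2$, the path $Q_r$ is unique. Continuity follows from this uniqueness and the compactness of $\Pi_\star$.
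\end{proof}

\begin{lemma}\label{l.critical}
Let $\pi$ maximize $\sJ$, and let $r=q+\nabla\xi\circ\pi$. Then $\nabla\xi\circ Q_r=\nabla\xi\circ\pi$, and $Q_r$ also maximizes $\sJ$.
\end{lemma}

\begin{proof}
Choose $R\geq1$ with $\pi\cleq R\,\Id$. For $\tau\in(0,1)$, let
\[
\pi'=\pi+\tau(Q_r-\pi),\qquad\kappa=\nabla\xi\circ\pi'-\nabla\xi\circ\pi,\qquad\beta=\la\pi'-\pi,\kappa\ra\geq0.
\]
Lemmas~\ref{l.xi} and~\ref{l.taylor} give
\[
0\geq\sJ(\pi')-\sJ(\pi)\geq\la Q_r-\pi,\kappa\ra-\beta-C\|\kappa\|^2\geq(\tau^{-1}-C)\beta.
\]
Fix $\tau$ so small that $\tau^{-1}>C$. Then $\beta=0$, so $\kappa=0$ and $\theta\circ\pi'=\theta\circ\pi$. Thus $\pi'$ is a maximizer with the same $r$, and $\pi'\cleq R\,\Id$. We can repeat the step with the same $\tau$. The iterates $Q_r+(1-\tau)^j(\pi-Q_r)$ converge uniformly to $Q_r$, and the lemma follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unique}]
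By Proposition~\ref{p.main}, $\sJ$ has a maximizer $\pi^\star\in\Pi_\star$. Let $\pi$ be any maximizer, and let $r=q+\nabla\xi\circ\pi$. By Lemma~\ref{l.critical}, $Q_r$ is a compatible maximizer. Applying \eqref{e.gap} with $\delta=0$, we see that $\xi$ is affine on the segment $[\pi^\star(s),Q_r(s)]$ for almost every $s$. Lemmas~\ref{l.critical} and~\ref{l.xi} then give
\[
\nabla\xi\circ\pi=\nabla\xi\circ Q_r=\nabla\xi\circ\pi^\star
\]
almost everywhere. By left-continuity, this holds on $(0,1]$.

Conversely, if $\nabla\xi\circ\pi=\nabla\xi\circ\pi^\star$, then $\sJ(\pi)=\sJ(\pi^\star)$ by Lemma~\ref{l.xi}. If $\xi$ is strictly convex on $\S^D_+$, then $\nabla\xi$ is injective there, so $\pi=\pi^\star$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.constrained}]
If $z$ is in the relative interior of $\cZ$, the preceding proof applies word for word in the constrained case. It gives $\pi^\star\in\Pi_\star$, so $\pi^\star(1)\cleq z$. If $z\notin\cZ$, then taking $y$ along a direction that separates $z$ from $\cZ$ shows that $\sP^z_q\equiv-\infty$, which is excluded.

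Suppose that $z$ is on the relative boundary of $\cZ$. There is $y_0\in\S^D$ such that $y_0\cdot(\sigma\sigma^\tp-z)$ is nonpositive and not identically zero on $\supp P_1$. Let $P_1'$ be the restriction of $P_1$ to the set where this function vanishes. By monotone convergence, as $\tau\nearrow\infty$, the quantity $\psi(r,y+\tau y_0)$ increases to the value of $\psi(r,y)$ for $P_1'$. Hence $P_1'\neq0$, and replacing $P_1$ by $P_1'$ does not change $\sP^z_q$. This replacement lowers the dimension of $\cZ$. After finitely many steps, we reach the first case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.diff}]
We work in the free case and write $\sJ_q$ for $\sJ$. By Theorem~\ref{t.unique}, the path $r_q=q+\nabla\xi\circ\pi$ is the same for all maximizers $\pi$ of $\sJ_q$. By Lemma~\ref{l.critical}, $\pi_q=Q_{r_q}$ is one of these maximizers. As $q'\to q$, every limit point of $\pi_{q'}$ in $\Pi_\star$ maximizes $\sJ_q$. Therefore $r_{q'}\to r_q$, and then $\pi_{q'}\to\pi_q$ in $L^2$ by Lemma~\ref{l.taylor}. Now
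\[
\sJ_{q'}(\pi_q)-\sJ_q(\pi_q)\leq\sup_\Pi\sJ_{q'}-\sup_\Pi\sJ_q\leq\sJ_{q'}(\pi_{q'})-\sJ_q(\pi_{q'}).
\]
By Lemma~\ref{l.taylor}, up to errors $O(\|q'-q\|^2)$, the left side is $\la\pi_q,q'-q\ra$ and the right side is $\la\pi_{q'},q'-q\ra$. The corollary follows.
\end{proof}

\section{Potts spin glasses}\label{s.potts}

Let $D\geq2$, and let $P_1$ be uniform on the standard basis of $\R^D$. Take $\xi(a)=\sum_{k,k'}\zeta(a_{kk'})$, where $\zeta(x)=\sum_{j\geq2}\beta_j^2x^j$ is a nonzero entire function. Condition \ref{H2} holds by the Schur product theorem. Writing $\one$ for the matrix whose entries all equal one, we recall from \cite{chen} the path
\[
\Psi^\star(s)=\frac sD\,\Id+\frac{1-s}{D^2}\,\one,\qquad s\in[0,1].
\]

\begin{corollary}\label{c.potts}
Suppose that $\xi$ is convex on $\S^D_+$, for instance that $\beta_j=0$ for odd $j$. Then $\sP_0$ has exactly one minimizer in $\Pi$. It has the form $\Psi^\star\circ\phi$ for an increasing function $\phi:[0,1]\to[0,1]$.
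\end{corollary}

\begin{proof}
If $\xi$ is affine on a segment $[a,b]$ in $\S^D_+$, then $\nabla\xi=(\zeta'(\cdot_{kk'}))_{k,k'}$ is constant on it by Lemma~\ref{l.xi}. Since $\zeta'$ is analytic and not constant, this forces $a=b$. So $\xi$ is strictly convex on $\S^D_+$. By Theorem~\ref{t.unique} and Proposition~\ref{p.main}, the minimizer $\pi^\star$ is unique and lies in $\Pi_\star$.

The functional $\sP_0$ is invariant under conjugation by permutation matrices, hence so is $\pi^\star$. Here $\Lambda=\Id-\one/D$. We can therefore write $\pi^\star=\frac{\phi}D\Lambda+\phi_0\one$, with $\phi$ and $\phi_0$ nonnegative and increasing. By compatibility, the entries of $\pi^\star(s)$ add up to one, so $\phi_0=D^{-2}$. The bound $\tr\pi^\star\leq1$ then gives $\phi\leq1$. Since $\Psi^\star(s)=\frac sD\Lambda+D^{-2}\one$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}
\small

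\bibitem{AAC} G.~Alberti, L.~Ambrosio, and X.~Cabr\'e. On a long-standing conjecture of E.~De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property. \emph{Acta Appl. Math.}, 65:9--33, 2001.

\bibitem{AC} A.~Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 335:1429--1444, 2015.

\bibitem{BS} E.~Bates and Y.~Sohn. Parisi formula for balanced Potts spin glass. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{chen} H.-B. Chen. Parisi PDE and convexity for vector spins. arXiv:2311.10446, 2023.

\bibitem{chen.potts} H.-B. Chen. On Parisi measures of Potts spin glasses with correction. \emph{Electron. Commun. Probab.}, 29, 2024.

\bibitem{CHI} H.-B. Chen, F.-H. Ho, and V.~Issa. A formula for the free energy of non-convex vector spin glasses. arXiv:2610.18744, 2026.

\bibitem{CI} H.-B. Chen and V.~Issa. Uniqueness of Parisi measures for enriched convex vector spin glass. arXiv:2504.15818, 2025.

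\bibitem{CIM} H.-B. Chen, V.~Issa, and J.-C. Mourrat. The convex structure of the Parisi formula for multi-species spin glasses. arXiv:2508.06397, 2025.

\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with nonconvex interactions. \emph{Probab. Math. Phys.}, 6:1--80, 2025.

\bibitem{guerra} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.}, 233:1--12, 2003.

\bibitem{ho} F.-H. Ho. Convergence of the free energy of vector spin glasses with non-convex interactions. arXiv:2609.39307, 2026.

\bibitem{issa} V.~Issa. Existence and uniqueness of permutation-invariant optimizers for Parisi formula. arXiv:2407.13846, 2024.

\bibitem{JT} A.~Jagannath and I.~Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.}, 144:3135--3150, 2016.

\bibitem{KRU} S.~Kudekar, T.~Richardson, and R.~Urbanke. Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. \emph{IEEE Trans. Inform. Theory}, 57:803--834, 2011.

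\bibitem{pan} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{pan.potts} D.~Panchenko. Free energy in the Potts spin glass. \emph{Ann. Probab.}, 46:829--864, 2018.

\bibitem{pan.vec} D.~Panchenko. Free energy in the mixed $p$-spin models with vector spins. \emph{Ann. Probab.}, 46:865--896, 2018.

\bibitem{talagrand} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.}, 163:221--263, 2006.

\bibitem{YJNP} A.~Yedla, Y.-Y. Jian, P.~S. Nguyen, and H.~D. Pfister. A simple proof of threshold saturation for coupled vector recursions. arXiv:1208.4080, 2012.

\end{thebibliography}

\end{document}
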